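\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,breaklinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Cl}{Cl}

\title{The Profinite Genus of Lamplighter Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the profinite genus of the wreath product $A\wr B$ of any two finitely generated abelian groups: it is a single point if $A$ is finite, and it is $\Pic(\Z[B])/\Aut(B)$ otherwise. In particular, every group $A\wr\Z^d$ is profinitely rigid in the absolute sense. The method extends to torsion-free virtually polycyclic $B$, but not to metabelian $B$. Modules built from aperiodic tilings show that $\Z^n\wr(\Z\wr\Z^2)$ has infinite genus, and that so does every finitely generated free solvable group of derived length at least three. The latter answers the solvable case of a question of Remeslennikov in the negative.
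\end{abstract}

\maketitle

\section{Introduction}

The finite quotients of a finitely generated residually finite group $\Gamma$ are recorded by its profinite completion $\wh\Gamma$, and the study of \emph{profinite rigidity} asks how much of $\Gamma$ this record retains. The \emph{genus} $\G(\Gamma)$ is the set of isomorphism classes of finitely generated residually finite groups $\Delta$ with $\wh\Delta\cong\wh\Gamma$. The group $\Gamma$ is \emph{profinitely rigid} (in the absolute sense) if $\G(\Gamma)$ is a single point.

Both behaviours occur among solvable groups. Finitely generated abelian groups are rigid, whereas a metabelian group can have infinite genus \cite{Pic74} and a group of derived length four can have uncountable genus \cite{NS21}. Remeslennikov asked whether free groups and free solvable groups are rigid \cite[Question 5.48]{Kou}.

Several positive results for metabelian groups have appeared recently. Wykowski proved that solvable Baumslag--Solitar groups \cite{Wyk25a} and free metabelian groups \cite{Wyk25b} are rigid. Among the \emph{lamplighter groups}
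\[
A\wr B=A[B]\rtimes B,\qquad A[B]=A\otimes\Z[B],
\]
rigidity was established for $\F_p^n\wr\Z$ by Blachar \cite{Bla24} and for $\Z^n\wr\Z$ by Nikolov and Wykowski \cite{NW25}. Our first theorem settles the question for all finitely generated abelian groups $A$ and $B$.

\begin{theoremA}\label{Thm::A}
Let $A$ and $B$ be finitely generated abelian groups, and let $T$ be the torsion subgroup of $B$. If $A$ is finite, then $A\wr B$ is profinitely rigid. If $A$ is infinite, then there is a bijection
\[
\G(A\wr B)\longleftrightarrow\Pic(\Z[B])/\Aut(B),
\]
and the following hold.
\begin{enumerate}[(i)]
\item For infinite $B$, the genus is finite if and only if $|T|$ is $1$ or a prime, and $A\wr B$ is rigid if and only if $|T|\in\{1,2,3,5,7,11,13,17,19\}$.
\item For finite $B$, the genus is finite, and $A\wr B$ is rigid if and only if $B\cong C_2\times C_2$ or $B\cong C_m$ with $m\le 11$ or $m\in\{13,14,17,19\}$.
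\end{enumerate}
In particular, $A\wr\Z^d$ is profinitely rigid for every $A$ and every $d$.
\end{theoremA}

The use of invertible modules to produce large genera goes back to Pickel \cite{Pic74}. Theorem~\ref{Thm::A} says that for these groups there is no other source of ambiguity. We deduce it from a structure theorem which also allows non-abelian $B$. Call a group \emph{admissible} if it is finitely generated abelian, or torsion-free and virtually polycyclic. Write
\[
A\cong\bigoplus_q(\Z/q)^{n_q},
\]
where $q$ ranges over $0$ and the prime powers. An \emph{$A$-form} over a group $Q$ is a $\Z[Q]$-module $\bigoplus_qP_q$ in which each $P_q$ is a finitely generated projective $(\Z/q)[Q]$-module with the same profinite completion as $(\Z/q)[Q]^{n_q}$.

\begin{theoremA}\label{Thm::B}
Let $A\ne0$ be a finitely generated abelian group and let $B$ be admissible, with $A$ and $B$ not both finite. Then $(Q,N)\mapsto N\rtimes Q$ is a bijection onto $\G(A\wr B)$ from the set of isomorphism classes of pairs in which $Q\in\G(B)$ and $N$ is an $A$-form over $Q$.
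\end{theoremA}

For non-abelian $B$, rigidity turns out to depend on the rank of the lamp group.

\begin{theoremA}\label{Thm::C}
Let $B$ be a torsion-free virtually polycyclic group of Hirsch length $h$.
\begin{enumerate}[(i)]
\item If $A\neq0$ and every non-zero $n_q$ is at least $h+2$, then $Q\mapsto A\wr Q$ is a bijection $\G(B)\to\G(A\wr B)$. In particular, for $n\ge h+2$ the group $\Z^n\wr B$ is profinitely rigid if and only if $B$ is.
\item If $B$ is poly-$\Z$, then $\Z\wr B$ is profinitely rigid if and only if $B$ is abelian.
\end{enumerate}
\end{theoremA}

For the remaining values of $n$, Theorem~\ref{Thm::B} reduces the problem to the classification of stably free modules of rank $n$, which we do not attempt. For non-abelian virtually polycyclic $B$ with torsion we prove only Proposition~\ref{Prop::Base}.

Our last result shows that Theorems~\ref{Thm::B} and~\ref{Thm::C}(i) fail for metabelian $B$. Write $\Psi_{r,l}$ for the free solvable group of rank $r$ and derived length $l$.

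\begin{theoremA}\label{Thm::D}
Let $n\ge1$ and $r,l\ge2$, and let $\Gamma$ be one of the groups
\[
\Z^n\wr(\Z\wr\Z^2),\qquad \Z^n\wr\Psi_{r,l},\qquad \Psi_{r,l+1}.
\]
Then $\Gamma$ has infinitely many pairwise non-isomorphic finitely generated subgroups $\Delta$ for which $\wh\Delta\to\wh\Gamma$ is an isomorphism. In particular, $\G(\Gamma)$ is infinite.
\end{theoremA}

Together with \cite{Wyk25b}, this settles the solvable case of Remeslennikov's question: for $r\geq 2$, the group $\Psi_{r,l}$ is profinitely rigid if and only if $l\le2$.

The proofs are arranged as follows. As in \cite{NW25}, the first task is to find a counterpart of the base group inside an unknown member of the genus. After the preliminaries of Section~\ref{Sec::Prelims}, we do this in Section~\ref{Sec::Base} by counting derivations, where \cite{NW25} uses the lower central series. In Section~\ref{Sec::Forms} we identify this subgroup as a module, split the extension and obtain Theorem~\ref{Thm::B}. Theorems~\ref{Thm::A} and~\ref{Thm::C} follow in Section~\ref{Sec::AC}. In Section~\ref{Sec::Aperiodic} we use an aperiodic tile set to build finitely presented modules which finite modules cannot detect, and in Section~\ref{Sec::D} we turn these into the subgroups of Theorem~\ref{Thm::D}.

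\section{Preliminary Results}\label{Sec::Prelims}

This section collects what we need on completions of modules, on projective modules and on derivations, and ends with a counting lemma. Modules are left modules unless stated otherwise. The completion $\wh N$ of a module $N$ is the inverse limit of its finite quotient modules, and $N$ is \emph{residually finite} if $N\to\wh N$ is injective. All wreath products and free solvable groups in the theorems above are residually finite \cite{Gru57}.

\subsection{Completions over Polycyclic Group Rings}

\begin{theorem}\label{Thm::Polycyclic}
Let $Q$ be a virtually polycyclic group.
\begin{enumerate}[(i)]
\item The ring $\Z[Q]$ is Noetherian on both sides, and its finitely generated modules are residually finite \cite{Hal54,Jat74,Ros76}.
\item Every member of $\G(Q)$ is virtually polycyclic \cite{SW91}.
\item If $Q$ is torsion-free, then $Q$ and $\wh Q$ have cohomological dimension equal to the Hirsch length of $Q$ (because $Q$ is good in the sense of \cite[I.2.6]{Ser97}).
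\end{enumerate}
\end{theorem}

By (ii) and (iii), the genus of an admissible group consists of admissible groups of the same Hirsch length.

\begin{lemma}\label{Lem::Exact}
If $Q$ is virtually polycyclic, then completion is an exact functor on finitely generated left (or right) $\Z[Q]$-modules.
\end{lemma}
\begin{proof}
Let $U\le N'\le N$ with $N'/U$ finite. Since $N/U$ is residually finite, some finite-index submodule of $N$ meets $N'$ precisely in $U$. Thus $N$ induces the full profinite topology on $N'$, and the lemma follows from the exactness of inverse limits of finite groups.
\end{proof}

Commutative domains are treated in \cite{Wyk25a}. The next lemma is the substitute that we need for group rings.

\begin{lemma}\label{Lem::Projective}
Let $Q$ be admissible, let $k$ be $\Z$ or $\F_p$, and let $P$ be a finitely generated $k[Q]$-module. If $\wh P$ is free over $\wh{k[Q]}$, then $P$ is projective.
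\end{lemma}
\begin{proof}
Let $C_*\to P$ be a resolution by finitely generated free $k[Q]$-modules. Its completion is exact and $\wh P$ is free, so the completion is split exact. Let $W=k[Q]$ or, if $Q$ is abelian, let $W$ be any finitely generated $k[Q]$-module. Then $\Hom(C_*,W)$ is a complex of finitely generated right modules, whose completion $\Hom(\wh C_*,\wh W)$ is exact in positive degrees. By Lemma~\ref{Lem::Exact} and residual finiteness, $\Ext^j_{k[Q]}(P,W)=0$ for all $j\ge1$.

If $Q$ is abelian, take $W$ to be the kernel of $C_0\to P$ to conclude. Otherwise $k[Q]$ has finite global dimension by Theorem~\ref{Thm::Polycyclic}(iii). Suppose that $P$ has projective dimension $j\geq1$. Then $\Ext^j(P,-)$ is right exact and is non-zero on some finitely generated module. It is therefore non-zero on $k[Q]$, a contradiction.
\end{proof}

\subsection{Projective Modules over Group Rings}

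\begin{theorem}\label{Thm::Commutative}
Let $X=\Z^d$ and let $T$ be a finite abelian group.
\begin{enumerate}[(i)]
\item Finitely generated projective modules over $k[X]$ are free when $k$ is $\Z$ or a field \cite{Swa78}. For a Dedekind domain $D$ one has $\Pic(D[X])=\Pic(D)$ \cite{BM67}.
\item If $R$ is a commutative Noetherian ring of dimension one, then every projective $R[X]$-module of constant rank at least two has $R[X]$ as a direct summand \cite{BLR85}.
\item The ring $\Z[\zeta_p]$, for $p$ prime, has trivial class group if and only if $p\le19$ \cite[Chapter 11]{Was97}.
\item The group $\Pic(\Z[T])$ is finite. It is trivial if and only if $T$ is one of the groups listed in Theorem~\ref{Thm::A}(ii) (see \cite{Cas74}, combined with (iii)).
\end{enumerate}
\end{theorem}

\begin{theorem}\label{Thm::Noncommutative}
Let $Q$ be a torsion-free virtually polycyclic group of Hirsch length $h$, and let $k$ be $\Z$ or $\F_p$.
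\begin{enumerate}[(i)]
\item Finitely generated projective $k[Q]$-modules are stably free \cite{Moo89}. Those of rank at least $h+2$ are free, as $k[Q]$ has Krull dimension at most $h+1$ \cite[Chapters 6 and 11]{MR01}.
\item If $Q$ is poly-$\Z$ and non-abelian, then $\Z[Q]$ has a stably free module of rank one which is not free \cite{Art83,Sta85}.
\end{enumerate}
\end{theorem}

\subsection{Derivations}
A \emph{derivation} from $\Gamma$ to a module $V$ is a map satisfying $\delta(gh)=\delta(g)+g\delta(h)$. Let $N$ be an abelian normal subgroup of $\Gamma$ with quotient $Q$, and let $k$ be $\Z$ or $\F_p$. Write $I$ for augmentation ideals, and put
\[
\cA=k[Q]\otimes_{\Z[\Gamma]}I_{\Z[\Gamma]},\qquad d(g)=1\otimes(g-1).
\]
Composition with $d$ identifies $\Hom_{k[Q]}(\cA,V)$ with $\Der(\Gamma,V)$ for every $k[Q]$-module $V$. The module $\cA$ is finitely generated if $\Gamma$ is, and there is a natural exact sequence \cite[Section VI.6]{HS97}
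\begin{equation}\label{Eq::Crowell}
0\longrightarrow k\otimes N\xrightarrow{\ d\ }\cA\longrightarrow I_{k[Q]}\longrightarrow0.
\end{equation}

\subsection{Kernels in Finite Quotients}
The following lemma is a special case of L\"uck approximation for amenable groups; compare \cite{LLS11}. We include a short proof.

\begin{lemma}\label{Lem::Folner}
Let $Q$ be an amenable group and $k$ a field such that $k[Q]$ is a domain. Let $0\ne c\in k[Q]$ and $\varepsilon>0$. There is a finite set $\Phi\subseteq Q$ such that, for every finite quotient $\ol Q$ into which $\Phi$ injects, left multiplication by $c$ on $k[\ol Q]$ has kernel of dimension at most $\varepsilon|\ol Q|$.
\end{lemma}
\begin{proof}
Choose a non-empty finite set $E$ such that $\Phi=\operatorname{supp}(c)E$ has $|\Phi|\le(1+\varepsilon)|E|$. The elements $cg$ with $g\in E$ are linearly independent and supported in $\Phi$, so they remain independent in $k[\ol Q]$. Hence $\Phi$ spans a subspace of dimension at most $|\Phi|-|E|\le\varepsilon|\Phi|$ in the cokernel $k[\ol Q]/ck[\ol Q]$.

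Let $Z\subseteq\ol Q$ map to a basis of the cokernel. The cokernel is a right module, so every translate $Zg$ also maps to a basis, whence $|Zg\cap\Phi|\le\varepsilon|\Phi|$. Averaging over $g\in\ol Q$ gives $|Z|\le\varepsilon|\ol Q|$. The kernel and the cokernel have the same dimension.
\end{proof}

\section{Locating the Base Group}\label{Sec::Base}

Let $\Gamma=M\rtimes B$ with $M=A[B]$, so that $\wh\Gamma=\wh M\rtimes\wh B$. Given $\Delta\in\G(\Gamma)$, we fix an identification $\wh\Delta=\wh\Gamma$. The natural candidate for the base of $\Delta$ is $\Delta\cap\wh M$, and the purpose of this section is to show that it is large enough.

\begin{proposition}\label{Prop::Base}
Let $A\ne0$ be a finitely generated abelian group, let $B$ be virtually polycyclic and let $\Delta\in\G(A\wr B)$. Put $N=\Delta\cap\wh M$ and $Q=\Delta/N$. Then $Q\to\wh B$ induces an isomorphism $\wh Q\cong\wh B$, and $N$ is a finitely generated $\Z[Q]$-module with $\wh N=\wh M\cong\wh{A[Q]}$.
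\end{proposition}

The main point is that $N$ is dense in $\wh M$. This is clear if $B$ is finite, as $\wh M$ is then open. Otherwise $B$ has an infinite poly-$\Z$ subgroup $B_0$ of finite index. Since $M\rtimes B_0\cong A^{[B:B_0]}\wr B_0$, we may replace $\Gamma$ and $\Delta$ by the corresponding finite-index subgroups without changing $N$ or $\wh M$. \emph{In the next two lemmas we therefore assume that $B$ is infinite and poly-$\Z$.}

The group $\wh B$ now has a finite subnormal series with factors $\wh\Z$. Its dense subgroup $Q$ is thus infinite and has a finite subnormal series with torsion-free abelian factors. In particular, $Q$ is amenable and left-orderable. Fix a prime $p$ such that $A$ maps onto $\F_p$, and put $R=\F_p[Q]$. Then $R$ is a domain, and by amenability it satisfies the Ore condition on both sides \cite{Tam54}.

\begin{lemma}\label{Lem::Derivation}
There is a derivation $\delta\colon\Delta\to R$ which does not vanish on $N$.
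\end{lemma}
\begin{proof}
Let $\cA$ be the $R$-module associated with $N\trianglelefteq\Delta$. We claim that some element of $d(N)$ is not $R$-torsion. If this fails, then $\cA$ has rank one by \eqref{Eq::Crowell}. There is then $\alpha\in\cA$ such that $\cA/R\alpha$ is torsion. Choose generators $\beta_1,\dots,\beta_s$ of $\cA$ and non-zero $c_j\in R$ with $c_j\beta_j\in R\alpha$.

Apply Lemma~\ref{Lem::Folner} to each $c_j$ with $\varepsilon=1/2s$. As $Q$ is dense in $\wh B$, there is a finite continuous quotient $\ol Q$ of $\wh B$, of order $m>2$, such that each $c_j$ has kernel of dimension at most $m/2s$ on $V=\F_p[\ol Q]$. A homomorphism $\cA\to V$ which kills $\alpha$ must send $\beta_j$ into the kernel of $c_j$. Hence
\[
\dim\Der(\Delta,V)=\dim\Hom_R(\cA,V)\le m+m/2.
\]
On the other hand, $\Der(\Delta,V)$ and $\Der(\Gamma,V)$ both equal the space of continuous derivations $\wh\Gamma\to V$, and
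\[
\Der(\Gamma,V)=\Hom_{\Z[B]}(M,V)\oplus\Der(B,V).
\]
The first summand has dimension at least $m$. The second contains the principal derivations, which form a space of dimension $m-1$. So $2m-1\le3m/2$, a contradiction. This proves the claim.

It follows that some homomorphism from $\cA$ to the skew field of fractions of $R$ is non-zero on $d(N)$. Since $\cA$ is finitely generated, right multiplication by a common denominator moves its image into $R$. Composing with $d$ gives $\delta$.
\end{proof}

\begin{lemma}\label{Lem::Dense}
The subgroup $N$ is dense in $\wh M$.
\end{lemma}
\begin{proof}
The homomorphism $\Delta\to R\rtimes Q$ given by $g\mapsto(\delta(g),gN)$ extends continuously to
\[
\wh\Delta\longrightarrow\F_p[[\wh Q]]\rtimes\wh Q.
\]
The kernel of the induced map $\wh\Delta\to\wh Q$ is the closure $\ol N$. Choose $a\in N$ with $\delta(a)\ne0$. Let $x\in\wh M$ have image $g\in\wh Q$. As $x$ commutes with $a$, we have $g\delta(a)=\delta(a)$ in $\F_p[[\wh Q]]$.

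Distinct elements of $\wh Q$ are linearly independent in $\F_p[[\wh Q]]$, and $Q$ embeds in $\wh Q$. Thus $g$ permutes the support of $\delta(a)$, a non-empty finite subset of $Q$, and so $g\in Q$. But $g$ maps trivially to $\wh B$, while $Q$ embeds in $\wh B$. Therefore $g=1$ and $x\in\ol N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop::Base}]
Return to the original group $B$. By Lemma~\ref{Lem::Dense}, we have $\wh Q=\wh\Delta/\ol N=\wh B$. The group $Q\le\wh B$ is residually finite, so it is virtually polycyclic by Theorem~\ref{Thm::Polycyclic}(ii). In particular it is finitely presented, and $N$ is a finitely generated $\Z[Q]$-module.

If $U\le N$ is a submodule of finite index, then $\Delta/U$ is virtually polycyclic and hence residually finite. So $\Delta$ induces the full module topology on $N$, that is, $\wh N=\ol N=\wh M$. Finally, $\wh M=\wh A[[\wh B]]=\wh A[[\wh Q]]=\wh{A[Q]}$ as modules over $\wh B=\wh Q$.
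\end{proof}

\section{Forms of the Base Module}\label{Sec::Forms}

In this section we identify the module found in Proposition~\ref{Prop::Base} and deduce Theorem~\ref{Thm::B}. Throughout, $Q$ is admissible, $\Lambda=\Z[Q]$ and $\Lambda_q=\Lambda/q\Lambda$.

\begin{proposition}\label{Prop::Forms}
A finitely generated $\Lambda$-module $N$ satisfies $\wh N\cong\wh{A[Q]}$ if and only if it is an $A$-form. In that case the map $H^2(Q,N)\to H^2(Q,\wh N)$ is injective.
\end{proposition}
\begin{proof}
An $A$-form has the required completion by definition. Conversely, suppose that $\wh N\cong\wh{A[Q]}$. Write $N[m]$ for the kernel of multiplication by $m$. As $N$ is Noetherian, there is $m\geq 1$ such that $N[m]$ and $A[m]$ are the $\Z$-torsion subgroups of $N$ and $A$. By Lemma~\ref{Lem::Exact}, the module $P_0=N/N[m]$ has completion $\wh\Lambda^{n_0}$. It is projective by Lemma~\ref{Lem::Projective}, so $N\cong P_0\oplus N[m]$. Passing to primary components, we may assume that $N$ and $A$ are $p$-groups of finite exponent.

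For such a group $W$ and $i\ge1$, put
\[
U_i(W)=W[p^i]\big/\big(W[p^{i-1}]+pW[p^{i+1}]\big).
\]
If $W$ is free over $\Z/p^j$, then $U_j(W)=W/pW$ and $U_i(W)=0$ for $i\ne j$. The functor $U_i$ commutes with completion by Lemma~\ref{Lem::Exact}. Hence the completion of $U_i(N)$ is free of rank $n_{p^i}$ over $\wh{\Lambda_p}$, and $U_i(N)$ is projective over $\Lambda_p$ by Lemma~\ref{Lem::Projective}.

Since idempotents lift modulo nilpotent ideals, $U_i(N)\cong P_{p^i}/pP_{p^i}$ for a finitely generated projective $\Lambda_{p^i}$-module $P_{p^i}$. Its completion is projective with free reduction modulo $p$, so it is free of rank $n_{p^i}$. Lift the map $P_{p^i}\to U_i(N)$ to $N[p^i]$, and add these lifts to obtain
\[
f\colon\bigoplus_iP_{p^i}\longrightarrow N.
\]
By construction, $U_i(f)$ is an isomorphism for every $i$. Multiplication by $p^{i-1}$ identifies $U_i(W)$ with $(p^{i-1}W)[p]/(p^iW)[p]$. By downward induction on $i$, the map $f$ is an isomorphism on each $(p^iW)[p]$. The exact sequences $0\to(p^iW)[p]\to p^iW\to p^{i+1}W\to0$ then show, by a second downward induction, that $f$ is an isomorphism. So $N$ is an $A$-form.

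The last assertion passes to finite direct sums and to direct summands, so it suffices to prove it for $N=\Lambda_q$. Let $C_*$ be a resolution of $\Z$ by finitely generated free $\Lambda$-modules. Then $\Hom(C_*,\Lambda_q)$ is a complex of finitely generated right $\Lambda$-modules with completion $\Hom(C_*,\wh{\Lambda_q})$. By Lemma~\ref{Lem::Exact}, the group $H^2(Q,\wh{\Lambda_q})$ is the completion of the finitely generated right module $H^2(Q,\Lambda_q)$, and the latter is residually finite.
\end{proof}

\begin{lemma}\label{Lem::Characteristic}
Let $A\neq0$, let $N$ be an $A$-form over $Q$, and put $\Delta=N\rtimes Q$. If $Q$ is infinite, then $N$ is the largest abelian normal subgroup of $\Delta$ with virtually polycyclic quotient. If $Q$ is finite and $A$ is infinite, then $N$ is the largest abelian normal subgroup of finite index.
\end{lemma}
\begin{proof}
Let $X$ be a subgroup of the relevant kind, and let $b\in Q$ be the image of an element of $X$. Then $b$ acts trivially on $N\cap X$. We must show that $b=1$.

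Suppose that $Q$ is infinite, and let $A$ map onto $\F_p$. The abelian group $N/(N\cap X)$ is finitely generated, so $(b-1)(N/pN)$ is finite. The module $N/pN$ maps onto $\F_p[\ol Q]$ for every finite quotient $\ol Q$. If $b$ is non-trivial in $\ol Q$, then $(b-1)\F_p[\ol Q]$ has dimension at least $|\ol Q|/2$. For $b\ne1$ these dimensions would be unbounded, so $b=1$.

If $Q$ is finite, then $m(b-1)N=0$ for some $m\geq1$. Since $\wh\Z[Q]$ is a summand of $\wh N$, we again get $b=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm::B}]
Given a pair $(Q,N)$, the group $N\rtimes Q$ is finitely generated and residually finite. Its completion is $\wh A[[\wh Q]]\rtimes\wh Q\cong\wh{A\wr B}$, so it lies in the genus.

Conversely, let $\Delta\in\G(A\wr B)$. Propositions~\ref{Prop::Base} and~\ref{Prop::Forms} exhibit $\Delta$ as an extension of some $Q\in\G(B)$ by an $A$-form $N$. The pushout of this extension along $N\to\wh N=\wh M$ is the preimage of $Q$ in $\wh M\rtimes\wh B$, which splits. By the injectivity in Proposition~\ref{Prop::Forms}, the original extension splits too.

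Finally, an isomorphism $N\rtimes Q\to N'\rtimes Q'$ carries $N$ onto $N'$ by Lemma~\ref{Lem::Characteristic}. It therefore induces compatible isomorphisms $Q\to Q'$ and $N\to N'$, which is what we mean by an isomorphism of pairs.
\end{proof}

\section{The Proofs of Theorems~\ref{Thm::A} and~\ref{Thm::C}}\label{Sec::AC}

It remains to count forms. In the abelian case this comes down to the following proposition. The Picard groups involved were studied by Bass and Murthy \cite{BM67}, whose Mayer--Vietoris method we follow while keeping track of the action of $\Aut(B)$.

\begin{proposition}\label{Prop::Pic}
Let $B=T\times X$, where $T$ is a non-trivial finite abelian group and $X=\Z^d$ with $d\ge1$. If $|T|=p$ is prime, then $\Pic(\Z[B])\cong\Cl(\Z[\zeta_p])$. Otherwise $\Aut(B)$ has infinitely many orbits on $\Pic(\Z[B])$.
\end{proposition}
\begin{proof}
Let $C\le T$ have prime order $p$, let $\nu\in\Z[T]$ be the sum of its elements, and put
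\[
R_1=\Z[T/C],\qquad R_2=\Z[T]/(\nu),\qquad R_3=\F_p[T/C].
\]
Then $\Z[B]$ is the fibre product of the surjections $R_1[X]\to R_3[X]\leftarrow R_2[X]$. This gives an $\Aut(X)$-equivariant exact sequence \cite[Section I.3]{Wei13}
\begin{multline*}
R_1[X]^\times\times R_2[X]^\times\longrightarrow R_3[X]^\times\xrightarrow{\ \partial\ }\Pic(\Z[B])\\
\longrightarrow\Pic(R_1[X])\times\Pic(R_2[X])\longrightarrow\Pic(R_3[X]).
\end{multline*}
If $T=C$, the three rings are $\Z$, $\Z[\zeta_p]$ and $\F_p$. The first map is then onto, because the cyclotomic units map onto $\F_p^\times$. The first assertion now follows from Theorem~\ref{Thm::Commutative}(i).

Suppose that $T\ne C$. The rings $R_1$ and $R_2$ embed in products of fields by means of the characters of $T$ which are, respectively, trivial and non-trivial on $C$. Two characters whose ratio has $\ell$-power order, with $\ell$ prime, are congruent modulo a prime above $\ell$, so they agree on every idempotent. Within either set of characters, we can pass from any character to any other by changing one primary component at a time. Hence $R_1$ and $R_2$ are reduced and have no non-trivial idempotents, so that $R_i[X]^\times=R_i^\times\times X$ for $i=1,2$. It follows that $\ker\partial\subseteq R_3^\times\times X$.

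The finite ring $R_3$ is not a field. It thus contains an idempotent $e\ne0,1$ or a nilpotent element $\eta\ne0$. Fix a basis element $x$ of $X$, and for $m\geq1$ define accordingly the unit
\[
u_m=(1-e)+ex^m\qquad\text{or}\qquad u_m=1+\eta(x+\dots+x^m).
\]
If $\partial u_m$ and $\partial u_{m'}$ lie in the same $\Aut(X)$-orbit, then the supports of $u_m$ and $u_{m'}$ in $X$ differ by an automorphism and a translation. But $m$ is the largest integer for which the ratio of two distinct points of the support of $u_m$ is an $m$-th power in $X$. So $m=m'$, and there are infinitely many $\Aut(X)$-orbits. As $\Aut(X)$ has finite index in $\Aut(B)$, the proof is complete.
\end{proof}

We shall twice use the following observation. If $P$ is a finitely generated module over $\Lambda=\Z[Q]$ with $P/IP\cong\Lambda/I$ for every two-sided ideal $I$ of finite index, then $\wh P\cong\wh\Lambda$. Indeed, the isomorphisms $P/IP\to\Lambda/I$ form an inverse system of non-empty finite sets.

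\begin{proof}[Proof of Theorem~\ref{Thm::A}]
The cases where $A=0$, or where $A$ and $B$ are both finite, are immediate. Otherwise Theorem~\ref{Thm::B} applies, with $\G(B)=\{B\}$. Put $\Lambda=\Z[B]$ and let $\bigoplus_qP_q$ be an $A$-form over $B$. Maximal ideals of $\Lambda$ have finite index, so $P_q$ has constant rank $n_q$.

For $q\ne0$, the quotient of $\Lambda/q\Lambda$ by its nilradical is a finite product of Laurent polynomial rings over finite fields. Hence $P_q$ is free by Theorem~\ref{Thm::Commutative}(i). If $A$ is finite, the only form is therefore $A[B]$, and $A\wr B$ is rigid.

If $A$ is infinite, then Theorem~\ref{Thm::Commutative}(ii), applied with $R=\Z[T]$, shows that every form is isomorphic to
\[
N_L=L\oplus\Lambda^{n_0-1}\oplus A_{\mathrm{tors}}[B]
\]
for some $L\in\Pic(\Lambda)$. Conversely every $N_L$ is a form, since invertible modules over finite rings are free. We recover $L$ as the determinant of $N_L$ modulo its $\Z$-torsion. Thus isomorphism classes of pairs correspond to $\Aut(B)$-orbits on $\Pic(\Lambda)$, which is the required bijection.

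The trivial class is an orbit by itself, so $A\wr B$ is rigid exactly when $\Pic(\Lambda)$ is trivial. Parts (i) and (ii) now follow from Proposition~\ref{Prop::Pic} and Theorem~\ref{Thm::Commutative}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm::C}]
We may assume that $B\neq1$. For (i), let $Q\in\G(B)$ and let $\bigoplus_qP_q$ be an $A$-form over $Q$. By Theorem~\ref{Thm::Noncommutative}(i), the module $P_0$ is free, as is $P_q/pP_q$ whenever $q$ is a power of $p$. So all $P_q$ are free and the form is $A[Q]$. Now apply Theorem~\ref{Thm::B}.

For (ii), the abelian case is part of Theorem~\ref{Thm::A}. If $B$ is non-abelian, let $P$ be the module of Theorem~\ref{Thm::Noncommutative}(ii). The Krull--Schmidt theorem gives $P/IP\cong\Z[B]/I$ for every ideal $I$ of finite index. Thus $P$ is a non-free $\Z$-form, and by Theorem~\ref{Thm::B} the group $P\rtimes B$ is a second member of $\G(\Z\wr B)$.
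\end{proof}

\section{Aperiodic Modules}\label{Sec::Aperiodic}

Call a $\Z[Q]$-module $S$ \emph{invisible} if $\Hom(S,V)=\Ext^1(S,V)=0$ for every finite $\Z[Q]$-module $V$. Over a virtually polycyclic group, Theorem~\ref{Thm::Polycyclic}(i) rules out non-zero finitely generated examples. In this section we construct finitely presented examples over metabelian groups. Machines and tilings have been encoded in modules over such groups before, in order to prove undecidability results; see Umirbaev \cite{Umi95} and Lohrey and Steinberg \cite{LS11}.

\begin{proposition}\label{Prop::Invisible}
Let $Q$ be $\Z\wr\Z^2$ or $\Psi_{r,l}$ with $r,l\ge2$. For every sufficiently large prime $p$ there is a non-zero, cyclic, finitely presented, invisible $\Z[Q]$-module $S$ with $pS=0$. If $Q=\Psi_{r,l}=F/R$ with $F$ free of rank $r$, then $S$ can be chosen to admit a derivation $\delta\colon F\to S$ with $\delta(R)=S$.
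\end{proposition}

By a theorem of Berger \cite{Ber66}, there is a finite set $\Sigma$ of Wang tiles which tiles $\Z^2$, but admits no tiling invariant under a finite-index subgroup. Let $p\ge|\Sigma|+2$ be prime, and identify $\Sigma$ with a subset of $\F_p\smallsetminus\{0,1\}$.

Let $H_0$ be a group containing elements $g_1,g_2$ which generate a copy of $\Z^2$. Let $K$ be a finitely generated group with an epimorphism $k\mapsto\bar k$ onto $H_0$. Let $L$ be the free abelian group on $\{a_g:g\in H_0\}$, written multiplicatively, and form
\begin{equation}\label{Eq::Q0}
Q_0=L\rtimes K,\qquad ka_gk^{-1}=a_{\bar kg}.
\end{equation}

Let $Y\subseteq\Sigma^{H_0}$ consist of those $y$ such that, for every $g$, the tile $y(g)$ matches $y(gg_1)$ horizontally and $y(gg_2)$ vertically. This space is compact, and it is non-empty because the left cosets of $\langle g_1,g_2\rangle$ can be tiled independently. The group $H_0$ acts on $Y$ by $(hy)(g)=y(h^{-1}g)$. No orbit is finite, since a point with finite orbit would restrict to a periodic tiling of $\langle g_1,g_2\rangle$.

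Let $S_0$ be the ring of locally constant functions $Y\to\F_p$, and let $v\in S_0$ be the constant function $1$. We make $S_0$ into a $\Z[Q_0]$-module by
\[
(a_gf)(y)=y(g)f(y),\qquad(kf)(y)=f(\bar k^{-1}y).
\]

\begin{lemma}\label{Lem::S0}
The module $S_0$ is generated by $v$ over $\Z[L]$. It is finitely presented and invisible over $\Z[Q_0]$.
\end{lemma}
\begin{proof}
The quotient of the ring $\Z[L]$ by $p$ and the elements $\prod_{\sigma\in\Sigma}(a_g-\sigma)$ is the ring of locally constant functions $\Sigma^{H_0}\to\F_p$. This ring maps onto $S_0$. The complement of $Y$ is the union of the translates of finitely many clopen sets, and by compactness the indicator functions of these translates generate the kernel. Thus $S_0=\Z[L]/J$, where the ideal $J$ is generated by finitely many $K$-orbits. As a $\Z[Q_0]$-module, $\Z[L]\cong\Z[Q_0/K]$ is finitely presented because $K$ is finitely generated, and $J$ is a finitely generated submodule. So $S_0$ is finitely presented.

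Let $V$ be a finite $\Z[Q_0]$-module with annihilator $J_V$ in $\Z[L]$. This is a $K$-invariant ideal of finite index, so it lies in only finitely many maximal ideals, and these are permuted by $K$. The maximal ideals containing $J$ correspond equivariantly to the points of $Y$, all of which have infinite orbits. Hence $J+J_V=\Z[L]$.

It follows at once that $\Hom(S_0,V)=0$. If $0\to V\to W\to S_0\to0$ is exact, then $JJ_VW=0$, and so $W=JW\oplus J_VW$ with $JW=V$. Both summands are $\Z[Q_0]$-submodules, so the extension splits.
\end{proof}

Taking $H_0=K=\Z^2$ proves Proposition~\ref{Prop::Invisible} for $\Z\wr\Z^2$. For free solvable groups we shall find a subgroup of finite index of the shape \eqref{Eq::Q0}. Let $F$ be free on $x_1,\dots,x_r$, and put
\[
R_1=F^{(l-1)},\qquad R=[R_1,R_1],\qquad H=F/R_1,\qquad Q=F/R.
\]
The group $H=\Psi_{r,l-1}$ is residually finite and left-orderable, and it contains $\Z^2$.

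\begin{lemma}\label{Lem::Loops}
There are a finite-index normal subgroup $F_0\ge R_1$ of $F$, elements $w_1,w_2\in R_1$ and a decomposition $F_0=\langle w_1\rangle*F_1$ with the following properties.
\begin{enumerate}[(i)]
\item The group $Q_0=F_0/R$ has the shape \eqref{Eq::Q0}, where $H_0=F_0/R_1$, the subgroup $K$ is the image of $F_1$, and $a_1$ is the image of $w_1$.
\item We have $w_1^{-1}w_2\in F_1\cap R_1$. Each non-trivial coset of $F_0$ has a representative $t$ such that $t^{-1}w_1t$ or $t^{-1}w_2t$ lies in $F_1\cap R_1$.
\item After renumbering the generators, the following holds for every $\Z[Q_0]$-module $W$ and $v\in W$. Let $\delta\colon F\to\Z[Q]\otimes_{\Z[Q_0]}W$ be the derivation with $\delta(x_1)=1\otimes v$ and $\delta(x_i)=0$ for $i>1$, and let $\pi$ be the projection onto the summand $1\otimes W=W$. Then $\pi\delta(w_1)=v$ and $\pi\delta(F_1)=0$.
\end{enumerate}
\end{lemma}
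\begin{proof}
Work in the Cayley graph of $H$, in which the edge $(h,x_i)$ runs from $h$ to $hx_i$. A shortest non-trivial word in $R_1$ traces an embedded cycle. After renumbering, we may assume that this cycle contains $x_1$-edges, say the edges $(h,x_1)$ with $h\in D$. Fix a left order on $H$. Translate the cycle by $(\min D)^{-1}$ and read it starting along the edge $(1,x_1)$. This gives a word $w_1\in R_1$ which begins with $x_1$, and whose remaining $x_1$-edges start at a finite set $D_1$ of elements greater than $1$. Using $\max D$ instead gives $w_2$ and a set $D_2$ of elements less than $1$.

Choose $H_0\trianglelefteq H$ of finite index such that $\{1\}\cup D_1\cup D_2$ injects into $H/H_0$. It contains $\Z^2$. Let $F_0$ be its preimage in $F$. Then $F_0=\pi_1(\Theta,1)$, where $\Theta$ is the Cayley graph of $H/H_0$. Let $e$ be the edge $(1,x_1)$ of $\Theta$. Each of the loops $w_1,w_2$ crosses $e$ exactly once, at its first step. Hence $\Theta\smallsetminus e$ is connected, and with $F_1=\pi_1(\Theta\smallsetminus e,1)$ we have $F_0=\langle w_1\rangle*F_1$ and $w_1^{-1}w_2\in F_1$.

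(i) As $w_1\in R_1$, the finitely generated group $F_1$ maps onto $H_0$. Define $\rho\colon F_0\to\Z\wr H_0$ by sending $w_1$ to the standard generator of the base group, and each $k\in F_1$ to $\bar k\in H_0$. Then $\rho(R_1)$ lies in the base group, so $\rho$ factors through $Q_0$. The normal closure $L$ of $w_1$ in $Q_0$ lies in the abelian group $R_1/R$ and is a cyclic $\Z[H_0]$-module. Therefore $\rho$ maps $L$ isomorphically onto $\Z[H_0]$. It follows that $L\cap K=1$ and $Q_0=L\rtimes K$.

(ii) Choose the representative $t$ so that $t^{-1}$ labels a path in $\Theta\smallsetminus e$ starting at $1$. The loop $t^{-1}w_it$ crosses $e$ only if $t\equiv h$ modulo $H_0$ for some $h\in\{1\}\cup D_i$. For $t\notin F_0$, this happens for at most one $i$.

(iii) For a word $u$, the element $\delta(u)$ is a sum of terms $\pm u'\otimes v$, one for each $x_1$-edge traversed, where $u'$ is the prefix of $u$ which ends at the initial vertex of that edge. The projection $\pi$ kills such a term unless $u'\in F_0$, that is, unless the edge maps to $e$.
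\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop::Invisible}]
It remains to treat $Q=\Psi_{r,l}$. Take $Q_0$ as in Lemma~\ref{Lem::Loops}, and put
\[
S=\Z[Q]\otimes_{\Z[Q_0]}S_0=\bigoplus_{t\in Q/Q_0}t\otimes S_0.
\]
By Lemma~\ref{Lem::S0} and Shapiro's lemma, $S$ is non-zero, cyclic, finitely presented and invisible. Let $\delta$ and $\pi$ be as in Lemma~\ref{Lem::Loops}(iii). Since $R$ is normal in $F$ and acts trivially on $S$, the image $\delta(R)$ is a submodule.

Given $g\in H_0$, choose $k\in F_1$ with $\bar k=g$. Put $u=kw_1k^{-1}$ and $c_g=w_1uw_1^{-1}u^{-1}\in R$. The restriction of $\pi\delta$ to $F_0$ is a derivation, and $\pi\delta(u)=kv=v$. As $w_1$ and $u$ act by the commuting operators $a_1$ and $a_g$, we obtain
\[
\pi\delta(c_g)=(1-a_g)\pi\delta(w_1)+(a_1-1)\pi\delta(u)=(a_1-a_g)v.
\]
The group $F_1\cap R_1$ acts trivially on $S_0$. By Lemma~\ref{Lem::Loops}(ii), the element $(w_1-1)(w_2-1)$ therefore kills $t\otimes S_0$ for $t\notin Q_0$, and acts on $1\otimes S_0$ as $(a_1-1)^2$.

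Consequently $\delta(R)\cap(1\otimes S_0)$, which is an ideal of the ring $S_0$, contains the functions
\[
y\longmapsto\big(y(1)-1\big)^2\big(y(1)-y(g)\big),\qquad g\in H_0.
\]
These functions have no common zero, because $1\notin\Sigma$ and no point of $Y$ is constant. They thus lie in no maximal ideal of $S_0$. Hence $1\otimes v\in\delta(R)$, and $\delta(R)=S$.
\end{proof}

\section{The Proof of Theorem~\ref{Thm::D}}\label{Sec::D}

In the fibre product construction of Platonov and Tavgen$'$ \cite{PT86}, subgroups with the same profinite completion as the ambient group arise from a finitely presented group with no finite quotients and trivial second homology. In the following analogue, an invisible module plays the role of that group.

\begin{lemma}\label{Lem::Pair}
Let $\Gamma$ be a finitely generated group with an abelian normal subgroup $N$ and quotient $Q$. Let $S$ be a finitely presented invisible $\Z[Q]$-module, and let $\delta\colon\Gamma\to S$ be a derivation with $\delta(N)=S$. Then $\Delta=\delta^{-1}(0)$ is a finitely generated subgroup with $N/(N\cap\Delta)\cong S$, and $\wh\Delta\to\wh\Gamma$ is an isomorphism.
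\end{lemma}
\begin{proof}
The derivation rule shows that $\Delta$ is a subgroup. As $\delta(ag)=\delta(a)+\delta(g)$ for $a\in N$, we have $\Gamma=N\Delta$. Put $N_0=N\cap\Delta$, so that $N/N_0\cong S$ and $\Delta/N_0\cong Q$.

In any finite quotient of $\Gamma$, the image of $N$ modulo the image of $N_0$ is a finite quotient of $S$, and is therefore trivial. So $\wh\Delta\to\wh\Gamma$ is surjective. Now let $\phi$ be a homomorphism from $\Delta$ to a finite group. Then $V=\phi(N_0)$ is a finite $\Z[Q]$-module. Since $\Ext^1(S,V)=0$, the restriction $\phi|_{N_0}$ extends to a module homomorphism $\psi\colon N\to V$. The formula $ag\mapsto\psi(a)\phi(g)$, for $a\in N$ and $g\in\Delta$, then defines a homomorphism on $\Gamma$ which extends $\phi$. So $\wh\Delta\to\wh\Gamma$ is injective.

For finite generation, consider the sequence \eqref{Eq::Crowell} with $k=\Z$, and regard $N$ as a submodule of $\cA$. For a subgroup $E\le\Gamma$ with $NE=\Gamma$, let $\cA_E\le\cA$ be the submodule generated by $d(E)$. Comparing the sequences \eqref{Eq::Crowell} for $E$ and for $\Gamma$ shows that $\cA_E$ maps onto $I_{\Z[Q]}$ and that
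\begin{equation}\label{Eq::Intersection}
\cA_E\cap N=E\cap N.
\end{equation}
Let $\theta\colon\cA\to S$ be the epimorphism induced by $\delta$. Its kernel contains $\cA_\Delta$ and meets $N$ in $N_0$, so it equals $\cA_\Delta$. Since $\cA$ is finitely generated and $S$ is finitely presented, $\cA_\Delta$ is finitely generated. We may therefore choose a finitely generated subgroup $E\le\Delta$ with $NE=\Gamma$ and $\cA_E=\cA_\Delta$. By \eqref{Eq::Intersection} we have $E\cap N=\Delta\cap N$, whence $E=\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm::D}]
In each case $\Gamma$ has an abelian normal subgroup $N$ whose quotient $Q$ is $\Z\wr\Z^2$ or $\Psi_{r,l}$. For the wreath products, take $N=\Z[Q]^n$. For $\Psi_{r,l+1}=F/[R,R]$, take $N=R/[R,R]$; in this case $\cA=\Z[Q]^r$. By \eqref{Eq::Crowell}, in every case $N$ is a non-zero submodule of a free $\Z[Q]$-module, with quotient torsion-free over $\Z$. For each prime $q$, the module $N/qN$ therefore embeds in a free $\F_q[Q]$-module. As $Q$ is residually finite, so is the module $N/qN$.

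Let $p$ be a large prime and let $S$ be given by Proposition~\ref{Prop::Invisible}. There is a derivation $\delta\colon\Gamma\to S$ with $\delta(N)=S$. For the wreath products, extend an epimorphism $\Z[Q]^n\to S$ to a derivation vanishing on $Q$. For $\Psi_{r,l+1}$, the derivation of Proposition~\ref{Prop::Invisible} factors through $F/[R,R]$. Lemma~\ref{Lem::Pair} now gives a finitely generated subgroup $\Delta_p\le\Gamma$ for which $\wh{\Delta_p}\to\wh\Gamma$ is an isomorphism. Put $N_p=N\cap\Delta_p$, so that $N/N_p\cong S$ and $pN\le N_p$.

We show that the isomorphism type of $\Delta_p$ determines $p$. If an element of an abelian normal subgroup of $\Delta_p$ has image $b\in Q$, then $(b-1)^2N_p=0$. The ring $\Z[Q]$ is a domain because $Q$ is left-orderable, so $b=1$. Thus $N_p$ is the largest abelian normal subgroup of $\Delta_p$.

For a prime $q\ne p$, multiplication by $q$ is bijective on $S$, so $N_p/qN_p\cong N/qN$ is a residually finite $\Delta_p$-module. By contrast, $N_p/pN_p$ contains the submodule
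\[
pN/pN_p\cong N/N_p\cong S,
\]
which is non-zero and has no non-zero finite quotient. Hence $p$ is the only prime $q$ for which the module $N_p/qN_p$ fails to be residually finite. The groups $\Delta_p$ are therefore pairwise non-isomorphic. As subgroups of $\Gamma$ they are residually finite, and so they represent infinitely many members of $\G(\Gamma)$.
\end{proof}

\end{document}
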